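\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\I}{\mathcal I}\newcommand{\J}{\mathcal J}\newcommand{\cD}{\mathcal D}
\newcommand{\bd}{\mathbf d}\newcommand{\de}{\partial}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\tay}{tay}

\title[An optimal small value estimate]{Differential Ideals, Sublevel Sets and\\ an Optimal Small Value Estimate\\ for Commutative Algebraic Groups}
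\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A small value estimate draws an arithmetic conclusion from a sequence of polynomials that are small, together with many derivatives, at many points of an algebraic group.
We prove such an estimate on every connected commutative algebraic group of dimension at least two, for derivatives along an analytic subgroup and for translates of a complex point by algebraic points.
If the values are smaller than Dirichlet's box principle provides, and the conditions are too many to be met along a curve or a subgroup, then the point is algebraic.
The exponent is optimal. The earlier estimates of Roy and Nguyen--Roy concern $\Ga\times\Gm$ and reach this exponent only in part of their range.
The proof replaces the resultant by a study of the connected components of the set where the values are small.
\end{abstract}

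\maketitle

\section*{Introduction}

A proof of algebraic independence usually produces polynomials with integer coefficients that take many small values on a commutative algebraic group.
The criteria of Gel'fond and Philippon \cite{PhC} use these values one at a time.
A small value estimate, in Roy's terminology, is a criterion that uses all of them together.
There is a limit to what it can say, because the box principle produces polynomials with small values at arbitrary points.
We show that, for derivatives and for translations by algebraic points, this limit is attained in every dimension.
Here is a typical case.

\begin{mainthm}\label{thm:A}
Let $g\ge2$, let $b_2,\dots,b_g$ be algebraic numbers linearly independent over $\Q$, and put $\de=\de/\de x_1+\sum_{j\ge2}b_jx_j\,\de/\de x_j$. Let $\theta\in\C\times(\C^\times)^{g-1}$ and
\[
g-1<\tau<g,\qquad \beta>\tau,\qquad \nu>g+\beta-\tau .
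\]
Suppose that for each large integer $D$ there is a nonzero $P_D\in\Z[x_1,\dots,x_g]$, of degree at most $D$ and with coefficients bounded by $\exp(D^\beta)$, such that $|\de^iP_D(\theta)|\le\exp(-D^\nu)$ for $0\le i\le D^\tau$. Then the coordinates of $\theta$ are algebraic.
\end{mainthm}

If $\nu<g+\beta-\tau$, such polynomials exist for every $\theta$.

Criteria with multiplicities were developed by Laurent and Roy \cite{LR}.
Roy showed that a conjectural small value estimate on $\Ga\times\Gm$ is equivalent to Schanuel's conjecture \cite{R01}, and then studied $\Gm$ and $\Ga$ \cite{R08,R10}.
In \cite{R13} he proved the case $g=2$, $b_2=1$ of Theorem~\ref{thm:A} (allowing $\tau=1$) under the stronger condition
\[
\nu>2+\beta-\tau+\frac{(\tau-1)(2-\tau)}{\beta+1-\tau};
\]
a direct use of Philippon's criterion requires $\nu>2+\beta$.
Nguyen and Roy \cite{NR} replaced the derivatives by $D^\sigma$ rational translates. They reached the optimal exponent for $3/2\le\sigma<2$ and asked whether it holds for all $1\le\sigma<2$.
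Both proofs rest on a lower bound for the multiplicity of the resultant.
Ghidelli \cite{Gh} extended that bound to arbitrary commutative algebraic groups, with a view to applications of this kind; see \cite{DTZ} for later work on the multiplicity.
We know of no earlier small value estimate that reaches Dirichlet's exponent in dimension three or more.

To state the general result, let $G$ be a connected commutative algebraic group of dimension $g\ge2$ over a number field $k\subset\C$, embedded in a projective space as in Section~\ref{sec:comp}.
Let $\de_1,\dots,\de_w$ be linearly independent invariant derivations defined over $k$, spanning $W\subseteq\Lie G(\C)$.
Let $\gamma_1,\dots,\gamma_r\in G(k)$ be linearly independent over $\Z$, generating a group $\Gamma$.
Fix real numbers $\tau,\sigma\ge0$, with $\tau=0$ exactly when $w=0$ and $\sigma=0$ exactly when $r=0$.
For a connected algebraic subgroup $G'$ put
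\[
\rho(G')=\tau\dim\frac{W}{W\cap\Lie G'}+\sigma\rk\frac{\Gamma}{\Gamma\cap G'},\qquad \rho=\rho(0)=w\tau+r\sigma .
\]
Let $\varepsilon=1$ if $W$ contains the Lie algebra of a nonzero connected algebraic subgroup, and $\varepsilon=0$ otherwise.
Let $e_G=1$ if $G$ is linear, and $e_G=2$ otherwise.
For $\kappa\in\N^w$ we write $|\kappa|=\max\kappa_i$.
If $P$ is a form of degree $d$, then $\de^\kappa P(x)$ means $\de^\kappa(P/X_l^d)(x)$, where $X_l$ is the first coordinate of largest modulus at $x$.

\begin{mainthm}\label{thm:B}
Assume that
\begin{gather}
\rho(G')>\dim G/G'\quad\text{for every connected $\overline\Q$-subgroup $G'\ne0,G$},\label{H1}\\
g-1+\varepsilon\tau<\rho<g,\label{H2}\\
\beta>\max\{1,\tau\}+e_G\sigma,\qquad \nu>g+\beta-\rho.\label{H3}
\end{gather}
Let $\theta\in G(\C)$. Suppose that for each large integer $D$ there is a form $P_D$ of degree $D$, not identically zero on $G$, whose coefficients are integers of $k$ with all conjugates bounded by $\exp(D^\beta)$, such that
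\begin{equation}\label{small}
\bigl|\de^\kappa P_D(\theta+m_1\gamma_1+\dots+m_r\gamma_r)\bigr|\le\exp(-D^\nu)\qquad(|\kappa|\le D^\tau,\ |m_i|\le D^\sigma).
\end{equation}
Then $\theta\in G(\overline\Q)$, and for large $D$ all the values in \eqref{small} are zero.
\end{mainthm}

There are about $D^\rho$ conditions in \eqref{small}, and the exponent $\nu$ gains all of $\rho$.
Except for the cases of equality, the lower bounds in \eqref{H1} and \eqref{H2} and the bound on $\nu$ are necessary (Proposition~\ref{prop:sharp}).

The theorem does not cover translations by transcendental points, nor the range of Roy's conjecture, so it does not imply Schanuel's conjecture.
A proof of the latter was announced by OpenAI in December 2026, see \cite[Remark 1]{La}. We have not seen that proof and make no use of it.

\section*{Plan of the paper and methodology}

Section~\ref{sec:prel} fixes the compactification of $G$ and collects the tools.
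Section~\ref{sec:ideal} studies the ideal generated by the derivatives and translates of a form.
As in \cite{R13,NR}, a zero estimate shows that it has finitely many zeros in $G$, and their multiplicities force their heights to be small.

In those papers the resultant then yields an algebraic zero near $\theta$, which is tested against a polynomial of much lower degree. The loss in the exponent arises in this descent.
We compare two consecutive degrees instead, as Gel'fond did in one variable.
In Section~\ref{sec:sub} we consider the set of complex points where the derivatives and translates of a form are all small.
We prove that the component of $\theta$ contains a zero of the ideal (Proposition~\ref{prop:exist}), and that the component of a zero is tiny and contains no other zero (Proposition~\ref{prop:unique}).
Applied to $P_DP_{D+1}$, this shows that the zero attached to $\theta$ does not depend on $D$.
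Section~\ref{sec:main} concludes the proof and discusses optimality.

The main new step is Proposition~\ref{prop:unique}.
We construct sections that solve a system of differential equations with constant coefficients \emph{modulo the ideal}.
Algebraically, their jets at the different zeros can be prescribed independently.
Analytically, the equations carry these jets along any path on which the ideal is small.
A path between two zeros thus gives many approximate linear relations that are not exact, and Liouville's inequality for a determinant forbids this.
The statement resembles the non-splitting theorem for isolated singularities \cite{Le}.
The use of multiplier ideals for division comes from Ein and Lazarsfeld \cite{EL}, and interpolation on isolated components goes back to Chardin and Philippon \cite{CP}.

\section{Preliminaries on commutative algebraic groups}\label{sec:prel}

\subsection{The compactification}\label{sec:comp}
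We enlarge $k$ so that it contains $\sqrt{-1}$ and $G$ is an extension of an abelian variety $A$ by $G_0=\Ga^a\times\Gm^b$.
Following Serre \cite{Se}, let $X=G\times^{G_0}(\PP^1)^{a+b}$, with its projection $\pi:X\to A$.
This is a smooth projective variety on which $G$ acts, so invariant derivations are regular vector fields on $X$.
The boundary is an invariant divisor $B=B_a+B_m$, whose two parts come from the additive and the multiplicative factors. We write $1_B,1_{B_a},1_{B_m}$ for the canonical sections.
Multiplication by $N\ge1$ extends to a finite map $[N]:X\to X$, with $[N]^*B_a=B_a$ and $[N]^*B_m=NB_m$.

Let $L_3$ be the pull-back of a symmetric very ample bundle on $A$. For a large integer $c_0$, the bundles $L_1=\mathcal O(B_a)L_3^{c_0}$ and $L_2=\mathcal O(B_m)L_3^{c_0}$ are globally generated and $L=L_1L_2L_3$ is very ample.
We embed $X$ by a basis $X_0,X_1,\dots$ of $H^0(L)$. We have
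\begin{equation}\label{double}
[2]^*L_1\cong L_1L_3^{3c_0},\qquad [2]^*L_2\cong L_2^2L_3^{2c_0},\qquad [2]^*L_3\cong L_3^4 .
\end{equation}
For $\bd\in\N^3$ put $L^\bd=L_1^{d_1}L_2^{d_2}L_3^{d_3}$.
The multigraded ring $\mathcal R=\bigoplus_\bd H^0(L^\bd)$ is finitely generated, since the $L_i$ are globally generated, and we fix homogeneous generators.
A basis of $H^0(L_i)$ gives a smooth metric on $L_i$ and a Weil height $h_i\ge0$.
We put $h_\bd=\sum d_ih_i$ and $h=h_{(1,1,1)}$.
Finally, we complete the $\de_i$ to a $k$-basis $\de_1,\dots,\de_g$ of $\Lie G$, which gives coordinates $z$ for the map $\exp:\C^g\to G(\C)$.

\subsection{Moderate quantities}
Until the end of Section~\ref{sec:sub} we assume \eqref{H1}--\eqref{H3}. The integer $D$ is large, and implied constants do not depend on it. Fix $\nu'$ with $g+\beta-\rho<\nu'<\nu$ and put
\[
T=\lfloor D^\tau\rfloor,\quad K=\lfloor D^\sigma\rfloor,\quad H=D^\beta,\quad V=D^{\nu'},\quad U=D^\nu,\quad \eta=H/(D+T).
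\]
Then $K^rT^w\asymp D^\rho$, and
\begin{equation}\label{scales}
K^{e_G}+\log D=O(\eta),\qquad H=o(V),\qquad V=o(U),\qquad D^gH=o(D^\rho V).
\end{equation}
For $t\ge0$ let $\Sigma_t=\{\sum m_i\gamma_i:|m_i|\le tK\}$.
For fixed $t$, the points $\gamma\in\Sigma_t$ have height $O(K^{e_G})=O(\eta)$ \cite{Se}. By Liouville's inequality $\|1_B(\gamma)\|\ge e^{-O(\eta)}$, and the same bound follows at $\theta+\gamma$ for fixed $\theta\in G(\C)$.

A positive number is \emph{moderate} if it is at most $e^{O(H)}$.
A family in $k$ is moderate if it has a moderate common denominator and the conjugates of its members have moderate absolute values.
An element of a $k$-algebra with fixed generators, such as $\mathcal R$, is moderate if it is a polynomial of degree $O(D+T)$ in the generators with a moderate family of coefficients.
We use four elementary facts.

\begin{enumerate}
\item[(M1)] Consider derivations that send the generators to polynomials of bounded degree, whose coefficients have bounded denominators and conjugates of size $D^{O(1)}$. By the Leibniz rule, a product of $O(D+T)$ of them preserves moderate elements.
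\item[(M2)] Let $|\bd|=O(D+T)$. By B\'ezout's theorem a nonzero section $F$ of $L^\bd$ vanishes at $0$ to order $O(D+T)$. So $F$ is determined by the vector $\tay(F)$ of its derivatives at $0$ up to this order, in fixed trivializations of the $L_i$. This vector is moderate if $F$ is, by (M1). For every complex $F$, Cauchy's inequalities give $|\tay(F)|\le e^{O(H)}\|F\|_{L^2}$.
\item[(M3)] Let $\lambda$ be holomorphic and bounded by $e^{O(\eta)}$ on a ball of radius at least $e^{-O(\eta)}$. Multiplying a germ at the centre by $\lambda^{O(D+T)}$ increases the maximum of its derivatives $\de^\kappa$, $|\kappa|\le tT$, by at most a moderate factor. If $|\lambda|\ge e^{-O(\eta)}$ at the centre, the same holds for division, on shrinking the ball.
\item[(M4)] Given $D^{O(1)}$ points of $X(\C)$ and fixed generating sections of a line bundle, some integer combination of the sections, with coefficients $D^{O(1)}$, has norm at least $1$ at all the points. Indeed, each point excludes a proportion $O(1/R)$ of the combinations with coefficients in $[1,R]$.
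\end{enumerate}

\subsection{Liouville's inequality for linear systems}

\begin{lemma}\label{lem:liouville}
Let $\mathsf M$ be a matrix over $k$ of rank $R$, with $D^{O(1)}$ entries and moderate columns.
Let $S\subset X(\overline\Q)$ be a possibly empty finite set, stable under conjugation over $k$.
Let $\mathsf J$ be a matrix with as many columns as $\mathsf M$ and with $q$ rows for each $y\in S$.
Suppose that its entry in row $(y,i)$ and column $j$ is the value at $y$ of a moderate section $F_{ij}$ of $L^\bd$, in a frame at $y$ whose norm and inverse norm are moderate.
Suppose also that $\mathsf J$ is surjective on $\ker\mathsf M$.
Then the complex image of $\binom{\mathsf M}{\mathsf J}$ has a subspace of codimension
\[
O\Bigl(V^{-1}\Bigl(RH+q\sum_{y\in S}\bigl(H+h_\bd(y)\bigr)\Bigr)\Bigr)
\]
in which every vector $v$ has a preimage of norm at most $e^{V/10}|v|$.
\end{lemma}

\begin{proof}
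The matrix has rank $n=R+q|S|$, and a nonzero minor of order $n$ contains all rows of $\mathsf J$.
This minor is the coordinate of an element of the line $\bigotimes_y(L^\bd_y)^{\otimes q}$, which conjugation over $k$ changes only by a sign.
Expanding the determinant bounds the weighted sum of the $\log^+$ of its norms at all places of $k$ by $O(nH)$.
By the product formula, the minor has modulus at least $\exp(-O(nH+q\sum h_\bd(y)))$.
By the Cauchy--Binet formula the same bound holds for the product of the $n$ nonzero singular values.
Each of them is moderate, so the number of those below $e^{-V/10}$ obeys the stated bound.
The remaining singular vectors span the required subspace.
\end{proof}

\subsection{B\'ezout estimates and multiplier ideals}

\begin{lemma}\label{lem:bezout}
Let a nonzero ideal $\I\subset\mathcal O_X$ be generated by $D^{O(1)}$ forms of the same degree $O(D)$.
For an irreducible component $Y$ of its zero set, let $m_Y$ be the length of $\mathcal O_X/\I$ along $Y$.
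Then $\sum_{\dim Y=n}m_Y\deg Y=O(D^{g-n})$ for each $n$.
If the forms are moderate with integral coefficients, the isolated zeros satisfy $\sum m_\alpha h(\alpha)=O(D^{g-1}H)$.
\end{lemma}

\begin{proof}
Start with the cycle $C_0=X$. To pass from $C_i$ to $C_{i+1}$, discard the components on which $\I$ vanishes, and cut the others properly by an integer combination of the forms with coefficients $D^{O(1)}$.
Then $\deg C_i=O(D^i)$.
In the moderate case the arithmetic B\'ezout inequality \cite{BGS} gives $h(C_{i+1})\le O(D)h(C_i)+O(H)\deg C_i$, whence $h(C_g)=O(D^{g-1}H)$.
If $\dim Y=n$, no component discarded in the first $g-n$ steps contains $Y$.
So the first $g-n$ combinations form a regular sequence along $Y$, and $Y$ occurs in $C_{g-n}$ with multiplicity at least $m_Y$.
\end{proof}

Let $\I\neq0$ be generated by sections $Q_j$ of a line bundle $\Lambda$. The multiplier ideal $\J(\I^p)$ consists of the germs $f$ for which $|f|^2(\sum\|Q_j\|^2)^{-p}$ is locally integrable.
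We use the theorems of Nadel and Skoda in the following form, see \cite[\S\S9.4, 9.6]{Laz} and \cite{EL}.

\begin{theorem}\label{thm:NS}
Suppose that $\Lambda$ and $\Lambda K_X^{-1}$ are ample, and let $p\ge g$ be an integer.
\begin{enumerate}
\item[(i)] $\I^p\subseteq\J(\I^p)\subseteq\I^{p-g+1}$.
\item[(ii)] If $m>p$, then $H^1(\Lambda^m\otimes\J(\I^p))=0$. Hence a section of $\Lambda^m$ can be prescribed modulo $\J(\I^p)$ at any set of isolated zeros of $\I$, and required to lie in $\J(\I^p)$ everywhere else.
\item[(iii)] If $m>g+1$ and $\Lambda'$ is nef, every section of $\Lambda^m\Lambda'\otimes\J(\I^{g+1})$ has the form $\sum a_jQ_j$ with $a_j\in H^0(\Lambda^{m-1}\Lambda')$.
\end{enumerate}
\end{theorem}

\section{The differential ideals of a form}\label{sec:ideal}

In this section and the next, $P$ is a complex form of degree $d\in[D,3D]$ that does not vanish identically on $G$.

\subsection{Generators}

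\begin{definition}
For $t\ge0$, let $\I_t=\I_t(P)\subset\mathcal O_X$ be generated by the derivatives $\de^\kappa$, $|\kappa|\le tT$, of local equations of the translates $P(\cdot+\gamma)$, $\gamma\in\Sigma_t$.
Let $Z_t=Z_t(P)$ be the set of its zeros in $G(\C)$. For $x\in X(\C)$ put
\[
|P|_t(x)=\max\{|\de^\kappa P(x+\gamma)|:\ |\kappa|\le tT,\ \gamma\in\Sigma_t\}.
\]
The last notation is used for forms of any degree.
\end{definition}

Translating by $\Sigma_{t'}$ and applying $\de^\kappa$ with $|\kappa|\le t'T$ sends $\I_t$ into $\I_{t+t'}$. In particular $Z_{t+t'}+\Sigma_{t'}\subseteq Z_t$.

\begin{lemma}\label{lem:gen}
There is a constant integer $c$ such that, for $0\le t\le4$, the ideal $\I_t$ is generated by $D^{O(1)}$ forms $Q_j$ of degree $cd$. If $P$ is moderate, they can be taken moderate with integral coefficients, and such that on $X(\C)$
\[
|P|_t\le e^{O(H)}\max_j\|Q_j\|,\qquad |Q_j|_1\le e^{O(H)}|P|_{t+1}.
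\]
\end{lemma}

\begin{proof}
Since $L\boxtimes L$ is ample, the action $G\times X\to X$ is described by finitely many tuples $A_\iota(y,x)$ of forms of some bidegree $(c,c)$ over $k$. At each point of $G\times X$ every tuple vanishes or represents $y+x$, and not all vanish.
By the Nullstellensatz, $\max_\iota|A_\iota(y,x)|\gg\|1_B(y)\|^{O(1)}$ for coordinate vectors of norm $1$.

For $\gamma\in\Sigma_t$ and $z\in W$, let $\mathbf y(z)$ be the coordinates of $\gamma+\exp z$, divided by the coordinate that is largest at $\gamma$. We take the forms
\[
\de_z^\kappa P\bigl(A_\iota(\mathbf y(z),x)\bigr)\big|_{z=0}\qquad(\gamma\in\Sigma_t,\ |\kappa|\le tT).
\]
If $P$ is moderate, so are they, by (M1), and we clear their denominators.
Normalize the coordinates near a given point $x$ in the same way, and let $X_l$ be the largest coordinate at $x+\gamma$. Then
\[
P\bigl(A_\iota(\mathbf y(z),x)\bigr)=\lambda_\iota(z,x)^d\,(P/X_l^d)(x+\gamma+\exp z),
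\]
where $\lambda_\iota$ is the $l$-th entry of $A_\iota$.
The $\lambda_\iota$ are bounded on balls of fixed radius, and one of them has modulus at least $e^{-O(\eta)}$ at $(0,x)$.
The Leibniz rule shows that our forms generate $\I_t$, and (M3) gives both inequalities.
\end{proof}

\subsection{Finiteness of the set of zeros}

\begin{lemma}\label{lem:coset}
For fixed $t>0$ and large $D$, the set $Z_t$ contains no coset of a nonzero connected algebraic subgroup.
\end{lemma}

\begin{proof}
Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{PhZ} says the following. Let $\Sigma\ni0$ be finite. If a form of degree $O(D)$, nonzero on $G$, vanishes with its derivatives along $W$ of total order at most $gT'$ on the $g$-fold sum of $\Sigma$, then some connected subgroup $G''\ne G$ satisfies
\[
(T'+1)^{\dim W/(W\cap\Lie G'')}\,|(\Sigma+G'')/G''|=O(D^{\dim G/G''}).
\]
Suppose that $x+G'\subseteq Z_t$. Apply this to $P(A_\iota(x,\cdot))$ for a suitable $\iota$, with $T'=\lfloor tT/g\rfloor$ and $\Sigma=\Sigma_{t/g}+\Sigma'$, where $0\in\Sigma'\subset G'$.
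If $\Sigma'$ is large enough, then $G''\ne0$, and we get $D^{\rho(G'')}=O(D^{\dim G/G''})$.
Only finitely many pairs of exponents occur here, so $\rho(G'')\le\dim G/G''$ for large $D$.
A general specialization of $G''$ over $\overline\Q$ has the same dimension and no larger value of $\rho$. This contradicts \eqref{H1}.
\end{proof}

\begin{proposition}\label{prop:finite}
The set $Z_1$ is finite. If $P$ is moderate, then
\begin{equation}\label{heights}
T^w\sum_{\alpha\in Z_2}\bigl(H+Dh(\alpha)\bigr)=O(D^gH).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\dim Z_1\ge1$. Then for some $0\le j<g$ the sets $Z_{j/g}\supseteq Z_{(j+1)/g}$ have the same dimension $n$, with $1\le n<g$.
Let $Y$ be an $n$-dimensional component of the smaller one.
The sets $Y+\gamma$ with $\gamma\in\Sigma_{1/g}$ are components of $Z_{j/g}$.
They are distinct, because $\Gamma$ is torsion-free and $Y$ has finite stabilizer by Lemma~\ref{lem:coset}.

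Let $n_0=\dim(W\cap T_xY)$ at a general point $x\in Y$.
Among $\de_1,\dots,\de_w$ there are $w-n_0$ that are independent modulo $T_xY$. Every element of $\I_{j/g}$ vanishes on $Y+\gamma$ together with its derivatives up to order $T/g$ in these directions.
The length along $Y+\gamma$ is therefore $\gg T^{w-n_0}$, and Lemma~\ref{lem:bezout} gives
\begin{equation}\label{bad}
\rho-n_0\tau\le g-n .
\end{equation}
If $n_0=0$, or if $\tau\le1$ and $n_0<n$, this contradicts $\rho>g-1$.
If $\tau\le1$ and $n_0=n$, then $Y-x$ generates a subgroup whose Lie algebra lies in $W$. Thus $\varepsilon=1$, while \eqref{bad} gives $\rho\le g-1+\tau$, against \eqref{H2}.

There remains the case $\tau>1$, $n_0\ge1$.
The distribution $W\cap TY$ is integrable. Let $Y'\subseteq Y$, of dimension $n'$, be the Zariski closure of its local leaf through $x$, and let $G'\ne0$ be generated by $Y'-x$.
Ax's theorem \cite[Theorem 1]{Ax} says that if an irreducible germ of dimension $n_0$ in $\exp W$ is Zariski dense in $Y'-x$, then $Y'-x$ and $\exp W$ lie in an analytic subgroup of dimension at most $n'+w-n_0$.
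Hence $\dim(W+\Lie G')\le n'+w-n_0$, and so
\[
\rho-n_0\tau\ge\rho(G')+\tau(\dim G'-n')>g-n'\ge g-n .
\]
The strict inequality comes from \eqref{H1} if $G'\ne G$, and from $\tau>1$ if $G'=G$. Again this contradicts \eqref{bad}.

Finally, each point of $Z_2$ is an isolated zero of $\I_1$ of length at least $T^w$. Lemma~\ref{lem:bezout} gives \eqref{heights}.
\end{proof}

\begin{corollary}\label{cor:interp}
Fix $\theta\in G(\C)$ and put $c'=(g+1)c^2$. If $c'D\le n=O(D)$, there is a space $\mathcal F\subset H^0(L^n)_\C$ of dimension $\gg D^\rho$ whose elements are divisible by $1_B^{\,n-c'D}$ and satisfy $|F|_1(\theta)\ge e^{-O(H)}\|F\|_\infty$.
\end{corollary}

\begin{proof}
As $\rho<g$, linear algebra gives a form $P^*$ of degree $D$, nonzero on $G$, with $0\in Z_2(P^*)$.
By Proposition~\ref{prop:finite}, the points of $\Sigma_1$ are isolated zeros of $\I_1(P^*)$.
The $q\asymp D^\rho$ functionals $F\mapsto\de^\kappa F(\gamma)$, with $|\kappa|\le T$ and $\gamma\in\Sigma_1$, vanish on this ideal.
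By Theorem~\ref{thm:NS} with $p=g$, they are independent on the forms of degree $(g+1)cD$.

Choose $q$ monomials on which their matrix is invertible. Its rows are moderate, so its determinant has modulus at least $e^{-O(qH)}$, and half of its singular values are at least $e^{-O(H)}$.
We obtain a space of dimension at least $q/2$ of forms $F_0$ whose coefficients are bounded by $e^{O(H)}|F_0|_1(0)$.
We let $\mathcal F$ consist of the sections
\[
F(x)=F_0\bigl(A_*(-\theta,x)\bigr)\,\bigl(1_Bs^{2c_0+1}\bigr)(x)^{\,n-c'D}.
\]
Here the combination $A_*$ of the $A_\iota$ and the section $s$ of $L_3$ are given by (M4) for the points of $\theta+\Sigma_1$. The inequality follows from (M3).
\end{proof}

\subsection{The ideal along the boundary}

\begin{lemma}\label{lem:boundary}
If the forms $Q_j$ generate $\I_t$ with $t\ge1$, then $\|1_B\|^{2d}/\max_j\|Q_j\|$ is bounded near $B$. The bound may depend on $P$.
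\end{lemma}

\begin{proof}
By the valuative criterion for integral closure, it suffices to consider an arc $x\in G(\C(\!(\xi)\!))$ that meets $B$ with multiplicity $n>0$, and to show that $\I_1$ has order at most $2dn$ along it.
Lift $\pi(x)$ to $x_0\in G(\C[[\xi]])$ and put $u=x-x_0\in G_0(\C(\!(\xi)\!))$.
Then $n$ is the sum of the orders of the poles of the additive coordinates of $u$, and of the absolute values of the orders of its multiplicative coordinates.

The group $G_0$ acts on $H^0(L^d)$ by translation of $P/1_B^d$. The matrix entries are Laurent polynomials with exponents at most $d$ in absolute value.
Write $u\cdot P=\xi^{j}(P_0+\xi P_1+\cdots)$ with $P_0\ne0$. Applying the inverse of $u$ shows that $j\le dn$.
If $x_0(0)\notin Z_1(P_0)$, the order of $\I_1$ along $x$ is $dn+j\le2dn$, as required.

It remains to see that $Z_1(P_0)$ is empty.
The point $[P_0]$ lies in the closure of the orbit of $[P]$ in projective space.
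If its stabilizer were finite, the two orbits would coincide by dimension, and the orbit map would be finite. This would force $u\in G_0(\C[[\xi]])$, against $n>0$.
So $Z_1(P_0)$ is invariant under a subgroup of positive dimension, and Lemma~\ref{lem:coset} shows that it is empty.
\end{proof}

\section{Connected components of sublevel sets}\label{sec:sub}

From now on $P$ is moderate. In particular the points of $Z_1$ are algebraic.

\subsection{Existence of a zero}

\begin{proposition}\label{prop:exist}
Fix $\theta\in G(\C)$. If $D$ is large and $|P|_5(\theta)\le e^{-U}$, then $\theta$ is joined to a point of $Z_3$ by a path in $X(\C)$ on which $|P|_3\le e^{-2V}$.
\end{proposition}

\begin{proof}
Let $Q_j$ be the generators of $\I_4$, and put $\Lambda=L^{cd}$ and $\psi=\sum\|Q_j\|^2$.
By Lemma~\ref{lem:gen},
\begin{equation}\label{Qsmall}
|Q_j|_1(\theta)\le e^{-U+O(H)}.
\end{equation}
Taylor's formula then gives $\psi\le e^{-2U+O(H)}$ on the polydiscs
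\[
\Delta_\gamma=\theta+\gamma+\exp\{z:\ |z_i|\le e^{-U/T}\ (i\le w),\ \ |z_i|\le e^{-U}\ (i>w)\},\qquad\gamma\in\Sigma_1 .
\]
Let $\Omega$ be the union of the components of $\{\psi<e^{-6V}\}$ that contain these polydiscs.
If $\Omega$ meets $Z_4$, some $\theta+\gamma$ is joined to $Z_4$ by a path on which $|P|_4\le e^{-2V}$, and we translate this path by $-\gamma$.
So assume that $\Omega\cap Z_4=\emptyset$.

Put $p=2g+1$. Fix a constant $m>p$ such that $n=mcd\ge c'D+2pd$, and take $\mathcal F\subset H^0(\Lambda^m)_\C$ from Corollary~\ref{cor:interp}.
Let $\chi_0$ be a fixed smooth function that equals $1$ on $[0,1/2]$ and $0$ on $[3/4,\infty)$.
Put $\chi=\chi_0(e^{6V}\psi)$ on $\Omega$ and $\chi=0$ elsewhere.
Then $\chi$ is smooth, $|\bar\de\chi|\le e^{O(V)}$, and $\psi\ge e^{-6V}/2$ on the support of $\bar\de\chi$.

The metric of $\Lambda^mK_X^{-1}$, multiplied by $\psi^{-p}$, has curvature at least a fixed K\"ahler form.
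H\"ormander's estimate for singular metrics \cite[\S5]{De} therefore solves $\bar\de u=F\bar\de\chi$ with
\begin{equation}\label{hormander}
\int_X\|u\|^2\psi^{-p}\ll\int_X\|F\bar\de\chi\|^2\psi^{-p}\le e^{O(V)}\|F\|_\infty^2 .
\end{equation}
We take the minimal solution, which depends linearly on $F\in\mathcal F$.
The section $F'=\chi F-u$ is holomorphic, and $|\tay(F')|\le e^{O(V)}\|F\|_\infty$ by (M2).

On $\Delta_\gamma$ we have $\chi=1$, so $u=F-F'$ is holomorphic there. By \eqref{hormander} its $L^2$ norm in the coordinates $z$ is at most $e^{-pU+O(V)}\|F\|_\infty$; the change of volume form costs only $e^{O(\eta)}$.
To bound $\de^\kappa u$ at the centre for $|\kappa|\le T$, Cauchy's inequalities lose at most $e^{gU}$ for the volume and $e^{gU+O(H)}$ for the derivatives. Hence
\begin{equation}\label{FF}
|F-F'|_1(\theta)\le e^{-U+O(V)}\|F\|_\infty .
\end{equation}

The zeros of $\psi$ in the support of $\chi$ lie on $B$, where $\|F\|^2\psi^{-p}$ is locally bounded by Lemma~\ref{lem:boundary}.
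So $F'$ lies in $\J(\I_4^p)$, and Theorem~\ref{thm:NS}(iii) gives $F'=\sum a_jQ_j$.
Express the $a_j$ through monomials in the generators of $\mathcal R$. The matrix of $(a_j)\mapsto\tay(\sum a_jQ_j)$ has moderate columns and rank $O(D^g)$.
Lemma~\ref{lem:liouville}, with $S=\emptyset$, gives a subspace of its image whose codimension is $O(D^gH/V)=o(D^\rho)$.
Since $\dim\mathcal F\gg D^\rho$, there is a nonzero $F\in\mathcal F$ with $\tay(F')$ in this subspace.
For this $F$ the $a_j$ can be chosen with coefficients at most $e^{O(V)}\|F\|_\infty$.
Now \eqref{Qsmall} and \eqref{FF} give $|F|_1(\theta)\le e^{-U+O(V)}\|F\|_\infty$, which contradicts Corollary~\ref{cor:interp}.
\end{proof}

\subsection{Differential equations modulo the ideal}\label{sec:eq}
Differentiating $T$ times raises the degree in $L_3$ by $T$, which may be much larger than $D$. We absorb this by passing to division points.

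Let $N$ be the least power of $2$ with $DN^2\ge T$, and let $n_N=\deg[N]$.
By \eqref{double}, the bundle $\Lambda=[N]^*L^{cd}$ is $L^\bd$ for some $\bd$ with $D\le d_i=O(D+T)$ and $d_3\ge T$.
It is very ample of degree $O(n_ND^g)$, so $\dim H^0(\Lambda^m)=O(n_ND^g)$ for fixed $m$.
Each pull-back by $[2]$ adds to the logarithmic size of a section at most a constant times its degree. Summing a geometric series, we see that $[N]^*$ sends moderate forms of degree $cd$ to moderate sections of $\Lambda$.
In the same way, $h_\bd(y)\le cd\,h([N]y)+O(DN^2)$.
Thus \eqref{heights} gives, for $S=[N]^{-1}Z_2$,
\begin{equation}\label{heightsN}
T^w\sum_{y\in S}\bigl(H+h_\bd(y)\bigr)=O(n_ND^gH).
\end{equation}
Let $\tilde\I_t$ be the pull-back of $\I_t$, and let $\tilde Q_j=[N]^*Q_j$, where the $Q_j$ now generate $\I_2$.

By (M4) choose $s\in H^0(L_3)$ with $\|s\|\ge1$ on $S$.
Fix $\delta=D^{-C}$, with $C$ so large that $N\delta\le1/D$ and $\|s\|\ge1/2$ at $y+\exp z$ whenever $y\in S$ and $|z|\le2\delta$. Here $|z|$ is the Euclidean norm.
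For $\mathbf n\in\N^3$ put $E_{\mathbf n}=(1_{B_a}s^{c_0})^{n_1}(1_{B_m}s^{c_0})^{n_2}s^{n_3}\in H^0(L^{\mathbf n})$.
As $B_a$ and $B_m$ are invariant, $F\mapsto sE_{\mathbf n}\de_i(F/E_{\mathbf n})$ is a differential operator with regular coefficients. It defines a derivation of $\mathcal R$ that depends linearly on $s$, so (M1) applies to it.

Put $m=2g+2$ and $E=E_{m\bd}$. Let $\mu\in\Z[\sqrt{-1}]^g$ have size $D^{O(1)}$, and put
\[
\cD_i=\de_i-\mu_i,\qquad T_i=T\ \ (i\le w),\qquad T_i=1\ \ (i>w),\qquad \mathcal K=\{0,\dots,T-1\}^w .
\]
We consider the linear system
\begin{equation}\label{system}
s^{gT}E\,\cD_i^{T_i}(F/E)=\sum_ja_{ij}\tilde Q_j\qquad(1\le i\le g)
\end{equation}
in the unknowns $F\in H^0(\Lambda^m)_\C$ and $a_{ij}\in H^0(\Lambda^{m-1}L_3^{gT})_\C$.
For $y\in S$ put
\[
f_y(z)=\|E(y)\|\,(F/E)(y+\exp z).
\]
The \emph{jet} of $F$ at $y$ is the vector $(\cD^\kappa f_y(0))_{\kappa\in\mathcal K}$.

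\begin{lemma}\label{lem:jets}
Let $S'\subseteq S$ with $|S'|\gg n_NK^r$. Then \eqref{system} has a solution, with coefficients at most $e^{V/10}$ on the monomials, whose jets vanish on $S\smallsetminus S'$ and form a vector of norm $1$ on $S'$.
\end{lemma}

\begin{proof}
We first show that arbitrary jets $(v_{y,\kappa})$ on $S$ occur for some solution.
The function $\varphi_y=e^{\mu\cdot z}\sum_{\kappa\in\mathcal K}v_{y,\kappa}z^\kappa/\kappa!$ has the required jet and is killed by every $\cD_i^{T_i}$.
The points of $S$ are isolated zeros of $\tilde\I_1$.
Theorem~\ref{thm:NS}(i) and (ii), with $p=2g+1$, give a section $F$ such that $f_y\equiv\varphi_y$ modulo $\tilde\I_1^{\,g+2}$ at each $y\in S$, and $F\in\tilde\I_1^{\,g+2}$ at all other points of $X$.
Derivatives $\de^\kappa$ with $|\kappa|\le T$ send $\tilde\I_1^{\,g+2}$ into $\tilde\I_2^{\,g+2}$, and any first derivative sends it into $\tilde\I_1^{\,g+1}$.
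So $F$ has the prescribed jets, and the left sides of \eqref{system} lie everywhere in $\tilde\I_2^{\,g+1}$.
Theorem~\ref{thm:NS}(iii) provides the $a_{ij}$.

Now apply Lemma~\ref{lem:liouville}. The matrix $\mathsf M$ is obtained by applying $\tay$ to the difference of the two sides of \eqref{system}, and $\mathsf J$ gives the jets.
Since $d_3\ge T$, the rank of $\mathsf M$ is $O(n_ND^g)$, and the height attached to $\Lambda^mL_3^{gT}$ is $O(h_\bd)$.
The entries of $\mathsf J$ are the values of the moderate sections $s^{gT}E\,\cD^\kappa(F/E)$, for monomials $F$, in the frames $s^{gT}E/\|E(y)\|$.
By \eqref{heightsN} and \eqref{scales}, the subspace given by the lemma has codimension
\[
O(n_ND^gH/V)=o(n_ND^\rho).
\]
The vectors $(0,v)$ with $v$ supported on $S'$ lie in the image and form a space of dimension $|S'|T^w\gg n_ND^\rho$. So the two spaces share a unit vector.
\end{proof}

\subsection{Uniqueness of the zero}

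\begin{proposition}\label{prop:unique}
Let $D$ be large and $\alpha\in Z_3$. A path in $X(\C)$ that starts at $\alpha$, and on which $|P|_3\le e^{-V}$, stays in $\alpha+\exp\{|z|\le1/D\}$ and meets no other point of $Z_3$.
\end{proposition}

\begin{proof}
Suppose not. Stopping the path at a suitable time, we can write it as $\alpha+\exp(Nz(t))$, where $z(t)$ runs in the ball $|z|\le\delta$ from $0$ to a point $z^*\ne0$, and one of the following holds:
\begin{enumerate}
\item[(a)] $|z^*|=\delta$;
\item[(b)] $\alpha+\exp(Nz^*)\in Z_3$.
\end{enumerate}

\emph{Step 1: shortening the path.}
Write the derivatives that define $|P|_3(\alpha+\exp Nz)$ in the charts chosen at $z=0$. By (M3) this changes their maximum by a moderate factor.
They are then holomorphic and moderate on $|z|\le2\delta$, so on $|z|\le\delta$ they differ from their Taylor polynomials of degree $\lceil2V\rceil$ by at most $e^{-V+O(H)}$.
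Let $\varrho$ be the sum of the squared moduli of these polynomials. On the path $\varrho\le\varrho_0$, for some $\varrho_0=e^{-2V+O(H)}$.
The path therefore lifts to the bounded real algebraic set
\[
\varrho(z)+t_1^2=\varrho_0,\qquad |z|^2+t_2^2=\delta^2 .
\]
By \cite{DK}, a connected component of a real algebraic set of degree $n$ in $\mathbb R^l$, contained in the unit ball, has geodesic diameter $O_l(n^{l-1})$.
So we may replace the path by one of length $D^{O(1)}$ in $|z|\le\delta$, with the same ends, on which
\begin{equation}\label{onpath}
|P|_3(\alpha+\exp Nz)\le e^{-V+O(H)} .
\end{equation}

\emph{Step 2: choice of a solution.}
The set $S_0=[N]^{-1}(\alpha+\Sigma_1)$ lies in $S$ and has $\gg n_NK^r$ elements.
In case (a), take $S'=S_0$ and let $\mu$ be a Gaussian integer vector nearest to $V\overline{z^*}/(4\delta^2)$. Then
\[
|\mu\cdot z|\le V/4+O(1)\quad\text{for }|z|\le\delta,\qquad \operatorname{Re}(\mu\cdot z^*)=V/4+O(1).
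\]
In case (b), take $\mu=0$. Here $S_0+\exp z^*\subseteq S$. Since $\exp z^*\ne0$, a greedy choice gives $S'\subseteq S_0$ with $|S'|\ge|S_0|/3$ and $S'\cap(S'+\exp z^*)=\emptyset$.

Take the solution given by Lemma~\ref{lem:jets}. Fix $y\in S'$ and put $\phi(z)=e^{-\mu\cdot z}f_y(z)$, so that $\de^\kappa\phi=e^{-\mu\cdot z}\cD^\kappa f_y$.
On $|z|\le2\delta$ the norm of $E$ varies by a moderate factor, because the boundary is invariant and $1/2\le\|s\|\le D^{O(1)}$.
Hence $f_y$ and its derivatives of order $O(T)$ are at most $e^{V/10+O(H)}$ on $|z|\le\delta$.
We claim that
\begin{equation}\label{endpoint}
|\de^\kappa\phi(z^*)|\le e^{-V/8}\qquad(\kappa\in\mathcal K).
\end{equation}
In case (a) this is due to the factor $e^{-\mu\cdot z^*}$. In case (b) these derivatives vanish, because the jet at $y+\exp z^*\in S\smallsetminus S'$ is zero.

\emph{Step 3: transport along the path.}
Write $[N]y=\alpha+\gamma$ with $\gamma\in\Sigma_1$, and let $X_l$ be the largest coordinate at this point. Equation \eqref{system} reads
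\[
\cD_i^{T_i}f_y(z)=\sum_jb_{ij}(z)\,(Q_j/X_l^{cd})(\alpha+\gamma+\exp Nz),
\]
where the $b_{ij}$ are holomorphic and at most $e^{V/10+O(H)}$ on $|z|\le2\delta$.
By Lemma~\ref{lem:gen} and \eqref{onpath}, at every point of the path and for $|\kappa|\le T$ we have
\begin{equation}\label{flat}
|\de^\kappa\de_i^{T_i}\phi|\le e^{V/4+V/10-V+O(H)}\le e^{-V/2}\qquad(1\le i\le g).
\end{equation}
Consider the following polynomial in $\zeta\in\C^w$:
\[
\Pi_z(\zeta)=\sum_{\kappa\in\mathcal K}\de^\kappa\phi(z)\prod_{i\le w}\frac{(\zeta_i-z_i)^{\kappa_i}}{\kappa_i!} .
\]
For $i\le w$ the sum giving $\de\Pi_z/\de z_i$ telescopes, and only the terms $\de^\kappa\de_i\phi$ with $\kappa_i=T-1$ remain.
For $i>w$ every term contains $\de_i\phi$.
In both cases \eqref{flat} applies.
Integrating along the path shows that the coefficients of $\Pi_0-\Pi_{z^*}$ are at most $e^{-V/2+O(H)}$.
With \eqref{endpoint} we obtain
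\[
|\cD^\kappa f_y(0)|=|\de^\kappa\phi(0)|\le e^{-V/8+O(H)}\qquad(y\in S',\ \kappa\in\mathcal K).
\]
These $D^{O(1)}$ numbers form a vector of norm $1$, which is a contradiction.
\end{proof}

\section{The small value estimate}\label{sec:main}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Conditions \eqref{H1}--\eqref{H3} amount to finitely many strict inequalities. They remain true if we slightly decrease those of $\tau,\sigma$ that are positive.
After doing so we have $|P_D|_5(\theta)\le e^{-U}$ for large $D$.
Proposition~\ref{prop:exist} gives an algebraic point $\alpha_D\in Z_3(P_D)$, and a path from $\theta$ to $\alpha_D$ on which $|P_D|_3\le e^{-2V}$.

The parameters $T,K,V$ do not decrease with $D$. So, with the parameters of level $D$, we also have $\alpha_{D+1}\in Z_3(P_{D+1})$, and $|P_{D+1}|_3\le e^{-2V}$ on a path from $\theta$ to $\alpha_{D+1}$.
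The form $P=P_DP_{D+1}$ is moderate and nonzero on $G$, of degree at most $3D$.
By the Leibniz rule, $\alpha_D$ and $\alpha_{D+1}$ both belong to $Z_3(P)$, and $|P|_3\le e^{-2V+O(H)}\le e^{-V}$ on the union of the two paths.
Proposition~\ref{prop:unique} gives
\[
\alpha_D=\alpha_{D+1}\qquad\text{and}\qquad\theta\in\alpha_D+\exp\{|z|\le1/D\}.
\]
Thus the sequence $(\alpha_D)$ is eventually constant and converges to $\theta$. Hence $\theta$ is algebraic.

Finally, return to the original exponents and enlarge $k$ so that $\theta\in G(k)$. The values in \eqref{small} are then moderate elements of $k$, by (M1). Since $\nu>\beta$, Liouville's inequality shows that they vanish for large $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $G=\Ga\times\Gm^{g-1}$, $W=\C\de$ and $r=0$.
No proper algebraic subgroup has a Lie algebra containing $W$. So $\varepsilon=0$ and $\rho(G')=\tau>g-1$ for all $G'\ne G$.
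Regard $P_D1_B^D$ as a form of degree $D$. This changes the height and the bounds on the derivatives by moderate factors, which are absorbed by a slight increase of $\beta$ and decrease of $\nu$.
Theorem~\ref{thm:B} now applies.
\end{proof}

\begin{remark}
Take $w=0$ and $r=1$, with $\Z\gamma_1$ Zariski dense in $G$. Then \eqref{H1} and \eqref{H2} reduce to $g-1<\sigma<g$.
This covers, for example, a point of infinite order on a simple abelian variety.
For $G=\Ga\times\Gm$ it gives the exponent $\nu>2+\beta-\sigma$ asked for in \cite{NR}, under the same condition $\beta>1+\sigma$. The translates in \cite{NR} are one-sided, so one first translates $P_D$ by $\lfloor D^\sigma\rfloor\gamma_1$, at a cost of $O(D^{1+\sigma})$ in logarithmic height.
\end{remark}

\subsection{Optimality of the hypotheses}

\begin{proposition}\label{prop:sharp}
Assume only that $\rho<g$ and $\beta>\max\{1,\tau\}+e_G\sigma$.
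\begin{enumerate}
\item[(i)] If $\nu<g+\beta-\rho$, forms $P_D$ as in Theorem~\ref{thm:B} exist for every $\theta\in G(\C)$.
\item[(ii)] Suppose that $\rho(G')<\dim G/G'$ for some connected $\overline\Q$-subgroup $G'\ne0$, or that $\rho<g-1+\varepsilon\tau$. Then there is a transcendental $\theta$ for which such forms exist with all the values in \eqref{small} equal to zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Choose $\gg D^g$ monomials of degree $D$ that are linearly independent on $G$, and combine them with integer coefficients in $[0,e^H]$.
The $O(D^\rho)$ values in \eqref{small} have moderate modulus. Since $D^\rho(U+H)=o(D^gH)$, two combinations have all their values within $e^{-U}$ of each other. We take their difference.

(ii) In the first case let $Y=G'$. In the second let $Y$ be an irreducible curve over $\overline\Q$, taken inside a subgroup whose Lie algebra lies in $W$ if $\varepsilon=1$.
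We want the values to vanish for all $\theta\in Y$.
It suffices to impose, on each of the distinct translates $Y+\gamma$ with $\gamma\in\Sigma_1$, the vanishing of the derivatives of total order at most $wT$ along a complement in $W$ of $W\cap T_xY$, for a general $x\in Y(\overline\Q)$.
As in Lemma~\ref{lem:gen}, each derivative requires $O(1)$ forms of degree $O(D)$ to vanish on $Y$.
This amounts to $O(D^{\dim Y})$ independent linear equations in the coefficients of $P_D$, and they have moderate coefficients when written through Taylor expansions at a smooth algebraic point of $Y$.
The total is $O(D^{\rho(G')+\dim G'})$ in the first case and $O(D^{\rho-\varepsilon\tau+1})$ in the second. Both are $o(D^g)$, so Siegel's lemma provides $P_D$.
Any transcendental point of $Y$ serves as $\theta$.
\end{proof}

\end{document}
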